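\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\begin{trivlist}\item[]\textbf{Proof}}{\hfill$\diamond$\end{trivlist}}
\newenvironment{remark}{\begin{trivlist}\item[]\textbf{Remark}}{\end{trivlist}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
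\newcommand{\End}{\operatorname{End}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\AH}{\operatorname{AH}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\HHH}{\operatorname{HHH}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}

\begin{center}
{\LARGE Categorified Young idempotents close to\\[2mm]
Macdonald polynomials in the annulus}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Lukac \cite{Lukac} proved by skein theory that the closure $Q_\lambda$ of a Young idempotent of the Hecke algebra is the Schur function $s_\lambda$. The idempotents have since been categorified \cite{EH}, and so has the skein of the annulus \cite{QRS,GW,GHW}. Gorsky, Negu\c{t} and Rasmussen \cite{GNR} predicted that the categorified idempotents correspond to fixed points on Hilbert schemes. Their homology was computed for one row in \cite{Hog} and for one column in \cite{AH}.

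We determine the closures for all Young diagrams. The Poincar\'e series of the annular homology of the lift of $Q_\lambda$ is exactly the Macdonald polynomial $P_\lambda(q,t)$ (theorem \ref{T-main}). Lukac's equation is the Euler characteristic of this one, the case $q=t$. The annular homology of any complex in the block of $\lambda$ is a multiple of the dual Garsia--Haiman module (theorem \ref{T-shape}). For the Elias--Hogancamp idempotent of any standard tableau, we identify the closure itself as local cohomology on a flag Hilbert scheme (theorem \ref{T-tableau}).

The proof matches Kazhdan--Lusztig cells with strata of the Hilbert scheme. It rests on Haiman's theorems \cite{Hai1,Hai2} and on a version of the formality theorem of Ho and Li \cite{HL} that is compatible with adding a string.
\end{abstract}

\section{The Hecke category}\label{sec-hecke}

We work over $\C$. Our complexes have an internal and a cohomological grading. An element of internal degree $i$ and cohomological degree $j$ has \emph{weight} $s^iz^j$, and $\dim$ denotes the sum of the weights of a homogeneous basis. A monomial in front of an object is the shift that multiplies all weights by it, and a polynomial stands for a direct sum of shifts. $\Hom$ includes morphisms of all weights. We put
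\[
 t=s^2,\qquad q=s^2z^{-2}.
\]
Taking the Euler characteristic means setting $z=-1$, so that $q=t$.

Let $R=\C[\bx]=\C[x_1,\ldots,x_n]$ with $x_i$ of weight $t$, and let $r_i=(i,i+1)\in S_n$. The category $\cS_n$ of Soergel bimodules is generated by $R$ and the bimodules $B_i=s^{-1}R\otimes_{R^{r_i}}R$ under products, sums, summands and internal shifts. We write the product over $R$ by juxtaposition. Every $B\in\cS_n$ has a two-sided dual $B^\vee$. The homotopy category of bounded above complexes over $\cS_n$ is denoted by $\cK_n$.

The product over $\C$ is denoted by $\boxtimes$. \emph{Adding a string} is the functor $X\mapsto X\boxtimes\C[x_n]$ from $\cS_{n-1}$ to $\cS_n$. We use strict monoidal models for these categories and functors.

Let $F_i=[sR\to B_i]$ be the Rouquier complex, with $R$ in degree zero. It is invertible. The Grothendieck ring of $\cS_n$ is the Hecke algebra $H_n$, and the class $\sigma_i$ of $F_i$ satisfies $\sigma_i-\sigma_i^{-1}=s-s^{-1}$. Let $F_w$ be the complex of the positive permutation braid of $w$. For a Young subgroup $S_\nu$ whose longest element has length $l$, put $B_\nu=s^{-l}R\otimes_{R^{S_\nu}}R$.

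An object is \emph{built from} some others if it arises from them by finitely many shifts and cones. The following facts are standard (see \cite{EMTW,LW,GHMN}).
\begin{itemize}
\item[(S1)] $F_uF_w\simeq F_{uw}$ if the lengths add. Every bounded complex of Soergel bimodules for $S_\nu$ is built from the $F_w$ with $w\in S_\nu$.
\item[(S2)] $\Hom(F_u,F_w)$ is acyclic unless $u\geq w$ in the Bruhat order.
\item[(S3)] $B_\nu F_i\simeq s^{-1}zB_\nu$ for $r_i\in S_\nu$. There is a map $s^lR\to B_\nu$ whose cone is built from the $F_v$ with $1\neq v\in S_\nu$.
\end{itemize}

\section{Young diagrams and Macdonald polynomials}

\subsection{Young diagrams}

The boxes of a Young diagram $\lambda$ are the pairs $(i,j)$ with $i\geq0$ and $0\leq j<\lambda_{i+1}$. We write $\lambda'$ for the transpose, $\leq$ for the dominance order, and $n(\lambda)=\sum_{(i,j)\in\lambda}i$. A \emph{lower set} is a set of diagrams with $n$ boxes that is closed downwards under $\leq$.

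Let $V_\lambda$ be the irreducible $S_n$-module, with $V_{(n)}$ trivial, and let $\chi^\lambda$ be the corresponding character of $H_n$. We put $[k]=\frac{s^k-s^{-k}}{s-s^{-1}}$ and $[\lambda]!=\prod_i[\lambda_i]!$.

\subsection{Macdonald polynomials}

The Macdonald polynomial $P_\lambda(q,t)$ is $s_\lambda$ plus a combination of the $s_\mu$ with $\mu<\lambda$, and $P_\lambda(t,t)=s_\lambda$ (see \cite{Mac}). Its integral form is $c_\lambda P_\lambda$, where
\[
 c_\lambda=\prod_{b\in\lambda}\bigl(1-q^{\mathrm{arm}(b)}t^{\mathrm{leg}(b)+1}\bigr).
\]

Let $H$ be a bigraded $S_n$-module with $\dim H\in\mathbb{Q}((s))((z^{-1}))$. Its \emph{Poincar\'e series} $\ch H$ is the image of $\sum_\mu\dim\Hom_{S_n}(V_\mu,H)\,s_\mu$ under the substitution $p_k\mapsto(1-t^k)p_k$ of power sums. With this normalization $\ch(V_\mu\otimes R)=s_\mu$.

Let $\by=(y_1,\ldots,y_n)$ be variables of weight $q^{-1}$. The \emph{Garsia--Haiman module} $G_\lambda$ is the quotient of $\C[\bx,\by]$ by the polynomials which, as differential operators, kill $\det(x_k^iy_k^j)_{1\leq k\leq n,\,(i,j)\in\lambda}$. Haiman \cite{Hai1} proved that its Frobenius series is the modified Macdonald polynomial. For the dual module and our weights, his theorem reads
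\begin{equation}\label{E-haiman}
 \ch G_\lambda^*=t^{-n(\lambda)}c_\lambda P_\lambda(q,t).
\end{equation}
Macdonald's specialization formula \cite[VI.8]{Mac} then becomes
\begin{equation}\label{E-hooks}
 \sum_k a^k\dim\Hom_{S_n}(\Lambda^k\C^n,G_\lambda^*)=\prod_{(i,j)\in\lambda}(1+aq^jt^{-i}).
\end{equation}

\section{Idempotents in $\cK_n$}\label{sec-idem}

The indecomposable Soergel bimodules fall into two-sided Kazhdan--Lusztig cells. We label these by Young diagrams so that $B_{\lambda'}$ lies in the cell $\lambda$. The cells $\leq\lambda$ span a two-sided ideal which is closed under duals. A bimodule $B$ in the cell $\lambda$ is a summand of some $ZB_{\lambda'}Z'$ with $Z,Z'\in\cS_n$, and $\chi^\mu(B)=0$ unless $\mu\leq\lambda$.

We say that $X\in\cK_n$ has \emph{shape} $\lambda$ if
\begin{itemize}
\item $X$ is isomorphic in $\cK_n$ to a complex with terms in cells $\leq\lambda$, and
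\item $BX\simeq0$ for every $B$ in a cell $\mu\not\geq\lambda$.
\end{itemize}
This lifts the condition that an element of $H_n$ lies in the matrix block of $\lambda$. If $X$ has shape $\lambda$, then so has $XY$ for any $Y\in\cK_n$.

Elias and Hogancamp \cite{EH} constructed complexes $\bp_\lambda\in\cK_n$ that lift the central idempotents of $H_n$. We use only the following two of their properties.
\begin{itemize}
\item[(P1)] $\bp_\lambda$ has shape $\lambda$.
\item[(P2)] There is a sequence $0=X_0\to X_1\to\cdots\to X_m=R$ in $\cK_n$ whose cones are the $\bp_\lambda$, listed increasingly in a total order that refines $\leq$.
\end{itemize}
A standard tableau $T$ is a chain $\lambda^1\subset\cdots\subset\lambda^n=\lambda$ with $|\lambda^k|=k$. Its idempotent is
\[
 \bp_T=\bp_{\lambda^n}\bp_{\lambda^{n-1}}\cdots\bp_{\lambda^1},
\]
with strings added to the factors. It has shape $\lambda$.

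We also lift the quasi-idempotent of Aiston and Morton \cite{AM}, which is the one used in \cite{Lukac}. Let $\pi$ be the shortest element of the unique double coset with $S_\lambda\cap\pi S_{\lambda'}\pi^{-1}=1$, and put
\[
 \ba_\lambda=\bp_{(\lambda_1)}\boxtimes\bp_{(\lambda_2)}\boxtimes\cdots,\qquad
 \be_\lambda=\ba_\lambda F_\pi B_{\lambda'}F_\pi^{-1}.
\]
Here $\ba_\lambda$ symmetrizes the rows and $B_{\lambda'}$ antisymmetrizes the columns. The first half of the next proof follows an argument in \cite{AM}.

\begin{lemma}\label{L-am}
The complex $\be_\lambda$ has shape $\lambda$, and $\Hom(R,\be_\lambda)$ is quasi-isomorphic to $s^{n(\lambda)}\Hom(R,\ba_\lambda)$.
\end{lemma}
\begin{proof}
The factor $B_{\lambda'}$ puts all terms into cells $\leq\lambda$. Let $\mu\not\geq\lambda$. By (S1), the first claim follows if $B_{\mu'}F_d\ba_\lambda\simeq0$ for all $d\in S_n$. For $r_j\in S_\lambda$ we have $B_j\ba_\lambda\simeq0$, hence $F_j\ba_\lambda\simeq s\ba_\lambda$. Together with (S3), this lets us assume that $d$ is shortest in $S_{\mu'}dS_\lambda$.

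There is no matrix of zeros and ones with row sums $\lambda$ and column sums $\mu'$. So the group $S_{\mu'}\cap dS_\lambda d^{-1}$ is non-trivial. As $d$ is shortest, there are then $r_i\in S_{\mu'}$ and $r_j\in S_\lambda$ with $r_id=dr_j$, and $F_iF_d\simeq F_dF_j$. Thus $Y=B_{\mu'}F_d\ba_\lambda$ satisfies $s^{-1}zY\simeq sY$. Since $Y$ is bounded above, $\Hom(Z,Y)$ is acyclic for all $Z\in\cS_n$. A contraction of $Y$ can now be constructed from the top degree downwards.

For the second claim, the map in (S3) gives
\[
 s^{n(\lambda)}\Hom(R,\ba_\lambda)\simeq s^{n(\lambda)}\Hom(F_\pi,\ba_\lambda F_\pi)
 \to\Hom(F_\pi,\ba_\lambda F_\pi B_{\lambda'})\simeq\Hom(R,\be_\lambda).
\]
The cone is $\Hom(F_\pi,\ba_\lambda F_\pi C)$, where $C$ is built from the $F_v$ with $1\neq v\in S_{\lambda'}$. To compute its cohomology in a given degree, we may replace $\ba_\lambda$ by a bounded truncation $X$. Then $XF_\pi C$ is built from the complexes $F_uF_\pi F_v\simeq F_{u\pi v}$ with $u\in S_\lambda$. Each $u\pi v$ is longer than $\pi$, so the cone is acyclic by (S2).
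\end{proof}

\section{The derived skein $\cC_n$ of the annulus}\label{sec-skein}

Gorsky, Hogancamp and Wedrich \cite{GHW} define a dg category $\Tr(\cS_n)$ with the same objects as $\cS_n$. Its complex $\Hom_{\Tr}(B,B')$ is the Hochschild chain complex of the category $\cS_n$ with coefficients in $(Z,Z')\mapsto\Hom(BZ,Z'B')$. It lies in non-positive degrees. The category $H^0\Tr(\cS_n)$ is the ordinary horizontal trace, in which $BB'\cong B'B$.

The dg algebra $\cE_n=\Hom_{\Tr}(R,R)$ is the Hochschild complex of $\cS_n$. Its product is the shuffle map followed by the product of bimodules. Let $\Omega_n=R\otimes\Lambda(\theta_1,\ldots,\theta_n)$, with $\theta_i$ of weight $tz^{-1}$ and zero differential. The Hochschild--Kostant--Rosenberg map from $\Omega_n$ to the Hochschild complex of $R$ is a quasi-isomorphism of commutative dg algebras. It gives a map $\Omega_n\to\cE_n$. Adding a string gives a map $\cE_{n-1}\to\cE_n$ that extends $\Omega_{n-1}\subset\Omega_n$. We put
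\[
 A_n=\Omega_n\rtimes S_n,\qquad \bar A_n=R\rtimes S_n,
\]
and we quote two results.
\begin{itemize}
\item[(T1)] (\cite{GHW}) The cohomology ring of $\cE_n$ is $A_n$. Here $w\in S_n$ is the class of the identity of $F_w$ in the Hochschild complex of the dg category of bounded complexes, which is quasi-isomorphic to $\cE_n$.
\item[(T2)] (\cite{GW}) Let $\bS_\mu$ be the summand of $R$, in the Karoubi envelope of $H^0\Tr(\cS_n)$, cut out by a primitive idempotent of $\C S_n$ of type $\mu$. Every $B\in\cS_n$ is isomorphic there to a finite sum of internal shifts of the $\bS_\mu$. The product $\boxtimes$ corresponds to induction of symmetric group modules, and $B_{(n)}\cong[n]!\,\bS_{(1^n)}$.
\end{itemize}

Let $\cC_n=D(\cE_n)$ be the derived category of internally graded right dg modules. The \emph{closure} $\Delta(X)\in\cC_n$ of $X\in\cK_n$ is the total complex of the modules $\Hom_{\Tr}(R,X^i)$. For $B\in\cS_n$ and $Y\in\cK_{n-1}$ we have
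\begin{align}
 \RHom(\Delta(B),\Delta(X))&\cong\Hom_{\Tr}(B,X),\label{E-ff}\\
 \Delta(Y\boxtimes\C[x_n])&\cong\Delta(Y)\otimes^L_{\cE_{n-1}}\cE_n.\label{E-string}
\end{align}
Indeed, the natural maps are isomorphisms when all objects are the unit. By (T2) they are isomorphisms for Soergel bimodules. The general case follows since a bounded above complex is the union of its bounded subcomplexes and $\Delta(B)$ is compact. We regard $\bS_\mu$ as a summand of the free module. It is the lift of $s_\mu$.

The \emph{annular homology} of $M\in\cC_n$ is
\[
 \AH(M)=H\bigl(M\otimes^L_{\cE_n}\bar A_n\bigr).
\]
We abbreviate $\AH(X)=\AH(\Delta(X))$ and $\ch M=\ch\AH(M)$. By (T2), $\AH(X)$ is the cohomology of the complex with terms $H^0\Delta(X^i)$. This is the annular Khovanov--Rozansky complex of \cite{QRS,GW}.

\begin{lemma}\label{L-bimod}
We have $\Delta(B)\cong\bigoplus_\mu\chi^\mu(B)\,\bS_\mu$ for any $B\in\cS_n$.
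\end{lemma}
\begin{proof}
The multiplicity of $\bS_\mu$ in $\Delta(B)$ defines a trace on $H_n$. By (T2) its value on $B_\nu$ is $[\nu]!$ times the Kostka number $K_{\mu'\nu}$. The character $\chi^\mu$ has the same value, because the class of $B_\nu$ is $[\nu]!$ times the antisymmetrizing idempotent of $S_\nu$. The characters span the traces over $\C(s)$ and the Kostka matrix is invertible. So a trace is determined by these values.
\end{proof}

We write $\langle\cdots\rangle$ for the smallest triangulated subcategory that contains the given objects and is closed under shifts and arbitrary direct sums. It is also closed under filtered colimits of dg modules. We define
\[
 \cC_\lambda=\bigl\{M\in\langle\bS_\mu:\mu\leq\lambda\rangle\ \big|\
 \Hom(\bS_\mu,M)=0\mbox{ for all }\mu\not\geq\lambda\bigr\}.
\]
It follows at once that
\begin{equation}\label{E-orth}
 \Hom(\cC_\mu,\cC_\lambda)=0\qquad\mbox{unless }\mu\geq\lambda.
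\end{equation}

\begin{lemma}\label{L-shape}
If $X$ has shape $\lambda$, then $\Delta(X)\in\cC_\lambda$.
\end{lemma}
\begin{proof}
Lemma \ref{L-bimod} shows that $\Delta(X)\in\langle\bS_\mu:\mu\leq\lambda\rangle$. Let $\mu\not\geq\lambda$ and $B=B_{\mu'}$. For $Z,Z'\in\cS_n$ the complex
\[
 \Hom(BZ,Z'X)\cong\Hom(R,(BZ)^\vee Z'X)
\]
is acyclic, since $(BZ)^\vee Z'$ lies in cells $\leq\mu$. The filtration by the length of Hochschild chains now shows that $\Hom_{\Tr}(B,X)$ is acyclic. A shift of $\bS_\mu$ is a summand of $\Delta(B)$, so (\ref{E-ff}) finishes the proof.
\end{proof}

Let $\HHH^k(X)$ be the cohomology of the complex obtained by applying Hochschild cohomology $\HH^k$ to the terms of $X$. These groups form the triply graded homology, and $\HHH^0(X)=H(\Hom(R,X))$. It is known that they are determined by the annular complex \cite{QRS,GW,HL}. We include a proof to fix the conventions.

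\begin{lemma}\label{L-hhh}
We have $\HHH^k(X)\cong t^{-k}\Hom_{S_n}(\Lambda^k\C^n,\AH(X))$.
\end{lemma}
\begin{proof}
The functor $\HH^k\cong t^{-n}\HH_{n-k}$ is trace-like, so it factors through $H^0\Tr(\cS_n)$. By (T2) we get a natural isomorphism $\HH^k(B)\cong H^0\Delta(B)\otimes_{\bar A_n}\HH^k(R)$. The module $\HH^k(R)$ is free over $R$ on generators of weight $t^{-k}$. So it is $t^{-k}R\otimes U$ for an $S_n$-module $U$, and we have to show that $U\cong\Lambda^k\C^n$.

By (T2), $\HH^k(B_\nu)$ has the graded dimension of $[\nu]!\,t^{-k}(R\otimes U\otimes\sgn)^{S_\nu}$. On the other hand $\HH_{n-k}(B_\nu)=s^{-l}R\otimes_{R^{S_\nu}}\HH_{n-k}(R^{S_\nu})$. By Solomon's theorem on invariant differential forms, $\HH^k(B_\nu)$ therefore has the graded dimension of $[\nu]!\,t^{-k}(R\otimes\Lambda^{n-k}\C^n)^{S_\nu}$. Comparing lowest degrees, we see that $U\otimes\sgn$ and $\Lambda^{n-k}\C^n$ have equally many invariants under every Young subgroup. Hence they are isomorphic.
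\end{proof}

\section{Formality and the addition of a string}

It was conjectured in \cite{GHW} that $\cE_n$ is formal, and Ho and Li \cite{HL} proved this using character sheaves. We need formality of the maps $\cE_{n-1}\to\cE_n$ as well. We obtain both by lifting an averaging idempotent, a device familiar from separable extensions \cite{Bal}.

\begin{theorem}\label{T-formal}
There are dg $(A_n,\cE_n)$-bimodules $M_n$ with $H(M_n)\cong A_n$ as bimodules, such that
\[
 M_{n-1}\otimes^L_{\cE_{n-1}}\cE_n\cong M_n
\]
in the derived category of $(A_{n-1},\cE_n)$-bimodules.
\end{theorem}
\begin{proof}
Consider the bimodule $Y_n=A_n\otimes_{\Omega_n}\cE_n$, whose cohomology is $A_n\otimes_{\Omega_n}A_n$. Let $Z_n$ be its algebra of endomorphisms of weight $1$ in the derived category of $(A_n,\cE_n)$-bimodules. By adjunction, $Z_n$ is the space of maps $\Omega_n\to Y_n$ of weight $1$ in the derived category of $\Omega_n$-bimodules.

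We first show that $Z_n$ is finite-dimensional. Filter the Koszul resolution of the bimodule $\Omega_n$ by word length. This bounds $\dim Z_n$ by the dimension of the part of weight $1$ in
\[
 H(Y_n)\otimes\Lambda(\xi_1,\ldots,\xi_n)\otimes\C[\by],
\]
where $\xi_i$ has weight $t^{-1}z$ and $y_i$ has weight $t^{-1}z^2$. Now $H(Y_n)$ is a finite sum of unshifted copies of $\Omega_n$. If a monomial in the $x_i,\theta_i,\xi_i,y_i$ has internal degree zero, then its cohomological degree is the number of its factors $x_i$ and $y_i$. So a monomial of weight $1$ involves only odd variables, and there are finitely many of these.

The bimodule endomorphisms of weight $1$ of $A_n\otimes_{\Omega_n}A_n$ are spanned by the maps
\[
 \rho_w:1\otimes1\mapsto w^{-1}\otimes w,\qquad w\in S_n,
\]
because the image of $1\otimes1$ must commute with $R$. We show next that each $\rho_w$ lifts to $Z_n$. Left and right multiplication make $\End(F_w)$ a dg algebra over $R\otimes R$. As $F_w$ is invertible, its cohomology is $R$ in cohomological degree zero, and the two actions on it differ by $w$. So
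\[
 \End(F_w)\longleftarrow\tau_{\leq0}\End(F_w)\longrightarrow R
\]
are quasi-isomorphisms of dg algebras over $R\otimes R$. On Hochschild complexes they give quasi-isomorphisms of $\Omega_n$-bimodules. Hence the Hochschild complex of $\End(F_w)$ is isomorphic to the twisted bimodule $\Omega_nw$ in the derived category. It is a sub-bimodule of the Hochschild complex of the category of bounded complexes. By (T1) we obtain a derived bimodule map $\Omega_nw\to\cE_n$ that sends $w$ to $w$ in cohomology. This is the same as a map $\Omega_n\to w^{-1}\otimes\cE_n\subset Y_n$ that sends $1$ to $w^{-1}\otimes w$, and it lifts $\rho_w$.

The element $\varepsilon_n=\frac1{n!}\sum_w\rho_w$ is idempotent, and multiplication identifies its image with $A_n$. We choose idempotent lifts $\tilde\varepsilon_n\in Z_n$ by induction, starting with $\tilde\varepsilon_1=1$. Idempotents split in the derived category, and $M_n$ will be the image of $\tilde\varepsilon_n$.

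Put $\Omega'=\C[x_n]\otimes\Lambda(\theta_n)$. Its image in $\cE_n$ graded-commutes with the image of $\cE_{n-1}$, because the shuffle map is symmetric and $x_n$ acts equally on both sides of $B\boxtimes\C[x_n]$. So there is a functor
\[
 J(M)=A_n\otimes_{A_{n-1}\otimes\Omega'}\bigl(M\otimes^L_{\cE_{n-1}}\cE_n\bigr)
\]
on derived categories of bimodules, and $J(Y_{n-1})=Y_n$. The idempotent $f=J(\tilde\varepsilon_{n-1})\in Z_n$ lifts the average $\bar f$ of the $\rho_w$ over $S_{n-1}$. As $\varepsilon_n=\bar f\varepsilon_n\bar f$, it lies in the image of $fZ_nf$. Idempotents lift along any surjection of finite-dimensional algebras, so we can choose $\tilde\varepsilon_n\in fZ_nf$.

With this choice $M_n$ is a summand of $J(M_{n-1})$. The composite
\[
 M_{n-1}\otimes^L_{\cE_{n-1}}\cE_n\longrightarrow J(M_{n-1})\longrightarrow M_n
\]
induces in cohomology a map $A_n\to A_n$ of right modules that sends $1$ to $1$. It is therefore an isomorphism.
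\end{proof}

The functor $-\otimes^L_{A_n}M_n$ sends the free module to the free module and is bijective on its endomorphisms. So it is an equivalence, and from now on we identify $\cC_n$ with $D(A_n)$. The bimodule $M_n\otimes^L_{\cE_n}\bar A_n$ has cohomology only in degree zero, where it is $\bar A_n$. Using also (\ref{E-string}), we get
\begin{equation}\label{E-model}
\begin{gathered}
 \bS_\mu=V_\mu\otimes\Omega_n,\qquad \AH(M)=H(M\otimes^L_{A_n}\bar A_n),\\
 \Delta(Y\boxtimes\C[x_n])\cong\Delta(Y)\otimes_{A_{n-1}}A_n.
\end{gathered}
\end{equation}

\section{Basic facts on the Hilbert scheme}

Let $\Hilb_n$ be the Hilbert scheme of ideals of colength $n$ in $\C[x,y]$. The torus $(\C^*)^2$ acts on it, and all our sheaves are equivariant and quasi-coherent. The fixed points are the monomial ideals $I_\lambda$, whose quotient has the basis $x^iy^j$, $(i,j)\in\lambda$. Passing to an initial ideal shows that every non-empty closed torus-stable set contains a fixed point. Let $U_\lambda$ be the set of ideals whose quotient has the same monomials as a basis. It is open and affine.

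The nested Hilbert scheme $\Hilb_{n-1,n}\subset\Hilb_{n-1}\times\Hilb_n$ is smooth and irreducible. We denote its projections by $p_-$ and $p_+$, and the coordinates of the added point by $x_n,y_n$. Put $\Pi_n=\C[\bx,\by]\rtimes S_n$. We need the following theorems.
\begin{itemize}
\item[(H1)] (\cite{Hai1}) The reduced fibre product of $\Hilb_n$ and $\C^{2n}$ over $\C^{2n}/S_n$ is Cohen--Macaulay. Its structure sheaf pushes forward to a vector bundle $\cP=\cP_n$ on $\Hilb_n$ with an action of $\Pi_n$. We have $\cP^{S_n}=\cO$, and the fibre at $I_\lambda$ is the quotient $G_\lambda$ of $\C[\bx,\by]$.
\item[(H2)] (\cite[\S3.8]{Hai1}) We have $Rp_{+*}p_-^*\cP_{n-1}\cong\cP_n$, compatibly with the actions of $\Pi_{n-1}$, $x_n$ and $y_n$.
\item[(H3)] (\cite{BKR,Hai2}, see also \cite{Krug}) The functor $\Phi=\RHom(\cP,-)$ is an equivalence from the derived category of sheaves to that of bigraded right $\Pi_n$-modules. Its inverse is $-\otimes^L_{\Pi_n}\cP$. It matches bounded coherent complexes with bounded finitely generated ones.
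\end{itemize}

Let $L_\lambda$ be the set of ideals $I$ such that $y$ acts nilpotently on $\C[x,y]/I$ with Jordan type $\lambda$. Let $L$ be the union of all $L_\lambda$. For a lower set $\Sigma$, the union $L_\Sigma$ of the $L_\lambda$ with $\lambda\in\Sigma$ is closed.

\begin{lemma}\label{L-strata}
Every torus-stable open set that contains $I_\lambda$ contains $L_\lambda$. The set $U_\lambda$ meets $L_\nu$ only if $\nu\geq\lambda$. In particular $L_\lambda$ is a closed subset of $U_\lambda$.
\end{lemma}
\begin{proof}
Let $I\in L_\lambda$ and $W=\C[x,y]/I$. Then $y^jW/y^{j+1}W$ is a cyclic $\C[x]$-module of dimension $\lambda'_{j+1}$. Rescaling $y$ degenerates $W$ to the sum of these modules, and rescaling $x$ then degenerates it to $\C[x,y]/I_\lambda$. So $I_\lambda$ lies in the closure of the orbit of $I$, which proves the first claim. On $U_\lambda$ the rank of $y^j$ is at least $\lambda'_{j+1}+\lambda'_{j+2}+\cdots$, which proves the second.
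\end{proof}

Let $\cV_\mu=\Phi^{-1}(V_\mu\otimes\C[\bx])$, where $\by$ acts by zero. Define $\cV'_\mu$ in the same way with $\bx$ and $\by$ interchanged. The next lemma is the geometric reason for the triangularity in Haiman's proof of (\ref{E-haiman}).

\begin{lemma}\label{L-support}
$\cV_\mu$ is a coherent sheaf supported on $L_{\leq\mu}$. The same holds for $\cV'_\mu$ with $x$ and $y$ interchanged.
\end{lemma}
\begin{proof}
The punctual Hilbert scheme of length $m$ is irreducible of dimension $m-1$ \cite{Bri}. So the ideals in $L$ whose points have multiplicities $\nu$ form an irreducible set of dimension $n$, and the closures of these sets are the components of $L$. By (H1), $\by$ is a regular sequence on $\cP$, and $\cP/\by\cP$ is Cohen--Macaulay of dimension $n$. The sheaf $\cV_\mu$ is its multiplicity space for $V_\mu$. Hence the support of $\cV_\mu$ is a union of components of $L$.

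Let $I$ be a general point of the component for $\nu$. Then $y$ generates each local factor of $\C[x,y]/I$. So $I\in L_\nu$, and $\C[x,y]/(I,y)$ is reduced. The fibre of $\cP/\by\cP$ at $I$ is a quotient ring of $(\C[x,y]/(I,y))^{\otimes n}$, so it is reduced as well. It is therefore the ring of functions on the orderings of the points of $I$, which is the permutation module on $S_n/S_\nu$. This contains $V_\mu$ only if $\nu\leq\mu$.
\end{proof}

Let $D\subset\Hilb_{n-1,n}$ be the divisor $y_n=0$, and put
\[
 \alpha(\cF)=Rp_{+*}\bigl(Lp_-^*\cF\otimes^L\cO_D\bigr).
\]
This functor preserves bounded complexes with cohomology supported on $L$.

\begin{lemma}\label{L-ind}
We have $\Phi(\alpha\cF)\cong(\Phi(\cF)\otimes\C[x_n])\otimes_{\Pi_{n-1}\otimes\C[x_n,y_n]}\Pi_n$, where $y_n$ acts on $\C[x_n]$ by zero.
\end{lemma}
\begin{proof}
Write $\cF=N\otimes^L_{\Pi_{n-1}}\cP_{n-1}$. The sheaf $\cO_D$ is the cone of $y_n$. So (H2) gives $\alpha(\cF)\cong N\otimes^L_{\Pi_{n-1}}(\cP_n/y_n\cP_n)$. This is the image of the right hand side under $\Phi^{-1}$.
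\end{proof}

\section{Local cohomology calculations in $\cC_n$}

We pass from sheaves to $\cC_n$ by Koszul duality, as suggested in \cite{GHW} and carried out in \cite{HL}. Let $N$ be a complex of bigraded $\Pi_n$-modules. An element of $N^k$ of degree $i$ in $\bx$ and degree $j$ in $\by$ is given the weight $z^kt^iq^{-j}$. We define the dg $A_n$-module
\[
 \kappa(N)=\Bigl(N\otimes\Lambda(\theta_1,\ldots,\theta_n),\ d_N+\sum y_i\theta_i\Bigr),
\]
and we put $\Psi=\kappa\circ\Phi$. Then $\Psi(\cV_\mu)=\bS_\mu$. As a complex, $\kappa(N)$ computes $\RHom_{\C[\by]}(\C,N)$. Hence
\begin{equation}\label{E-homS}
 \RHom(\bS_\mu,\Psi\cF)\cong\RHom(\cV_\mu,\cF).
\end{equation}
Applying $\kappa$ to the induced module in lemma \ref{L-ind} gives
\begin{equation}\label{E-alpha}
 \Psi(\alpha\cF)\cong\Psi(\cF)\otimes_{A_{n-1}}A_n.
\end{equation}

The Koszul resolution of $\C$ over the exterior algebra shows that $\AH(M)$ is the cohomology of $M\otimes\C[\by]^*$ with differential $d_M-\sum\theta_iy_i$. Here $\C[\by]^*$ is the graded dual. The action of $\by$ on this factor makes $\AH(M)$ a $\Pi_n$-module, functorially in $M\in\cC_n$.

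For the rest of this section, $\cF$ is a bounded complex of sheaves with cohomology supported on $L$. The $y_i$ then act locally nilpotently on $H(\Phi\cF)$.

\begin{lemma}\label{L-koszul}
We have $\AH(\Psi\cF)\cong H(\Phi\cF)$ as bigraded $S_n$-modules. If $\Phi\cF$ is a single module, this is an isomorphism of $\Pi_n$-modules.
\end{lemma}
\begin{proof}
For any $N$, the complex $\kappa(N)\otimes\C[\by]^*$ is the Koszul complex of the operators $y_i\otimes1-1\otimes y_i$ on $N\otimes\C[\by]^*$. Setting $\theta_i=0$ and evaluating at $1\in\C[\by]$ is a natural chain map to $N$. It is a quasi-isomorphism if $\by$ acts on $N$ by zero. By extensions and unions it is one for $N=\Phi\cF$. If $N$ is a single module, the cohomology consists of the cycles of degree zero in $\theta$, and on these the two actions of $y_i$ agree.
\end{proof}

\begin{lemma}\label{L-lower}
Let the cohomology of $\cF$ be supported on $L_\Sigma$ for a lower set $\Sigma$. Then the cohomology of $\Phi(\cF)\otimes^L_R\C$ contains only the $V_\mu$ with $\mu\in\Sigma$, and $\Psi(\cF)\in\langle\bS_\mu:\mu\in\Sigma\rangle$.
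\end{lemma}
\begin{proof}
The functors involved can be computed by \v{C}ech and Koszul complexes, so they commute with filtered colimits. We may therefore assume that $\cF$ is a coherent sheaf. Put $N=\Phi\cF$.

Up to a shift we have $N\otimes^L_R\C\cong\RHom_R(\C,N)\otimes\sgn$. So the multiplicity space of $V_\mu$ in it is $\RHom(\cV'_{\mu'},\cF)$. If this is non-zero, then the two supports meet, so they share a fixed point $I_\nu$. Then $\nu\in\Sigma$. The Jordan type of $x$ at $I_\nu$ is $\nu'$, so $\nu'\leq\mu'$ by lemma \ref{L-support}. Hence $\mu\leq\nu$ and $\mu\in\Sigma$.

Now filter $N$ by the degree in $\by$. The subquotients $N_j$ are complexes of $\bar A_n$-modules on which $\by$ acts by zero. The cohomology of $N$ is finitely generated over $R$, so only finitely many $N_j$ are not acyclic. By the first part, the minimal projective resolution of $N_j$ is a bounded complex of shifts of the $V_\mu\otimes R$ with $\mu\in\Sigma$. Thus $\kappa(N)$ is built from the $\bS_\mu$ with $\mu\in\Sigma$.
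\end{proof}

Let $j:U_\lambda\to\Hilb_n$ be the inclusion. The local cohomology of $\cF$ along the locally closed set $L_\lambda$ is
\[
 \Gamma_\lambda\cF=j_*\,R\underline\Gamma_{L_\lambda}(j^*\cF).
\]
The next theorem says that inserting $\bp_\lambda$ into a closure has the effect of $\Gamma_\lambda$.

\begin{theorem}\label{T-layer}
We have $\Psi(\Gamma_\lambda\cF)\in\cC_\lambda$. If $\Delta(X)\cong\Psi(\cF)$ for some $X\in\cK_n$, then $\Delta(\bp_\lambda X)\cong\Psi(\Gamma_\lambda\cF)$.
\end{theorem}
\begin{proof}
The complex $\Gamma_\lambda\cF$ is supported on $L_{\leq\lambda}$, so lemma \ref{L-lower} gives the first condition for $\cC_\lambda$. For $\mu\not\geq\lambda$ we have $j^*\cV_\mu=0$ by lemmas \ref{L-strata} and \ref{L-support}. Adjunction and (\ref{E-homS}) then give the second condition.

Let $\Sigma_1\subset\cdots\subset\Sigma_m$ be the initial segments of the total order in (P2). The cones of the sequence
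\[
 0\to R\underline\Gamma_{L_{\Sigma_1}}\cF\to\cdots\to R\underline\Gamma_{L_{\Sigma_m}}\cF=\cF
\]
are the $\Gamma_\lambda\cF$. So $\Delta(X)$ has a filtration with cones $\Psi(\Gamma_\lambda\cF)\in\cC_\lambda$. By (P1), (P2) and lemma \ref{L-shape}, it has a second filtration with cones $\Delta(\bp_\lambda X)\in\cC_\lambda$, in the same order. The categories $\cC_\lambda$ are semi-orthogonal in this order by (\ref{E-orth}). Hence the cones of such a filtration are unique up to isomorphism.
\end{proof}

We define
\[
 \bQ_\lambda=\Psi(\Gamma_\lambda\cV_\lambda)\in\cC_\lambda.
\]

\begin{corollary}\label{C-cell}
We have $\Delta(\bp_\lambda B)\cong\chi^\lambda(B)\,\bQ_\lambda$ for any $B$ in the cell $\lambda$. In particular $\Delta(\bp_\lambda B_{\lambda'})\cong[\lambda']!\,\bQ_\lambda$.
\end{corollary}
\begin{proof}
By lemma \ref{L-bimod}, $\Delta(B)$ is the image of $\bigoplus_{\mu\leq\lambda}\chi^\mu(B)\cV_\mu$ under $\Psi$. For $\mu<\lambda$ we have $\Gamma_\lambda\cV_\mu=0$.
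\end{proof}
\begin{remark}
The class of $\bp_\lambda B_{\lambda'}$ in the Hecke algebra is $[\lambda']!$ times a primitive idempotent of type $\lambda$. All such idempotents are conjugate and have the closure $Q_\lambda$. Thus $\bQ_\lambda$ is the lift of $Q_\lambda$.
\end{remark}

The sheaf $j^*\cV_\lambda$ is supported on $L_\lambda$, so $\Gamma_\lambda\cV_\lambda=j_*j^*\cV_\lambda$. The cone of the map
\begin{equation}\label{E-unit}
 \cV_\lambda\longrightarrow\Gamma_\lambda\cV_\lambda
\end{equation}
is supported on $L_{<\lambda}$. Since $U_\lambda$ is affine, $\Phi(\Gamma_\lambda\cV_\lambda)$ is a single module, and lemma \ref{L-koszul} gives an isomorphism of $\Pi_n$-modules
\begin{equation}\label{E-ahq}
 \AH(\bQ_\lambda)\cong\Hom_{U_\lambda}(\cP,\cV_\lambda).
\end{equation}

\begin{theorem}\label{T-block}
For any $M\in\cC_\lambda$ we have $\AH(M)\cong G_\lambda^*\otimes\AH(M)^{S_n}$ as bigraded $S_n$-modules.
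\end{theorem}
\begin{proof}
We first show that $\cC_\lambda=\langle\bQ_\lambda\rangle$. By lemma \ref{L-lower} and (\ref{E-unit}), the cone of $\bS_\lambda\to\bQ_\lambda$ lies in $\langle\bS_\mu:\mu<\lambda\rangle$. Hence $\Hom(\bQ_\lambda,M)=\Hom(\bS_\lambda,M)$ for $M\in\cC_\lambda$. This functor preserves direct sums. If it vanishes on $M$, then $\Hom(\bS_\mu,M)=0$ for all $\mu\leq\lambda$, and so $M=0$. Thus $\bQ_\lambda$ is a compact generator of $\cC_\lambda$, which gives our claim by \cite[lemma 2.2.1]{SS}.

Embed $G_\lambda$ into $\C[\bx,\by]$ by a homogeneous $S_n$-equivariant section of the quotient map. Define the equivariant map
\[
 \gamma_M:\AH(M)\to\Hom\bigl(G_\lambda,\AH(M)^{S_n}\bigr),\qquad
 \gamma_M(m)(g)=\frac1{n!}\sum_{w\in S_n}mgw.
\]
This is a natural transformation between homological functors that preserve direct sums. So it suffices to show that $\gamma_M$ is bijective for $M=\bQ_\lambda$.

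We use (\ref{E-ahq}). Since $\cP^{S_n}=\cO$, evaluation at $1$ identifies the invariants with $\Gamma(U_\lambda,\cV_\lambda)$. Then $\gamma_M$ becomes composition with the natural map $G_\lambda\otimes\cO\to\cP$. By (H1) this map of vector bundles is an isomorphism at $I_\lambda$, hence on a torus-stable open set. That set contains $L_\lambda$ by lemma \ref{L-strata}, so it contains the support of $\cV_\lambda$ in $U_\lambda$. Therefore $\gamma_M$ is bijective.
\end{proof}

\section{Proof that $\ch\bQ_\lambda=P_\lambda$}

\begin{theorem}\label{T-main}
For any Young diagram $\lambda$, the annular homology of $\bQ_\lambda$ lies in even cohomological degrees and
\[
 \ch\bQ_\lambda=P_\lambda(q,t).
\]
Hence $\ch(\bp_\lambda B)=\chi^\lambda(B)P_\lambda(q,t)$ for any Soergel bimodule $B$ in the cell $\lambda$.
\end{theorem}
\begin{proof}
Let $N$ be the module (\ref{E-ahq}). Its part $N_j$ of degree $j$ in $\by$ has cohomological degree $2j$, which proves the first claim. By corollary \ref{C-cell}, $N$ is up to a shift a summand of the cohomology of a bounded above complex of finitely generated $\bar A_n$-modules. So each $N_j$ is finitely generated, and $\ch N$ is defined. By theorem \ref{T-block} and (\ref{E-haiman}), $\ch N$ is a scalar multiple of $P_\lambda$.

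The scalar is the coefficient of $s_\lambda$ in $\ch N$. Resolving each $N_j$ by the modules $V_\mu\otimes R$, we see that it is the graded Euler characteristic of the multiplicity space of $V_\lambda$ in $N\otimes^L_R\C$. We apply lemma \ref{L-lower} to the cone of (\ref{E-unit}). It shows that this multiplicity space does not change when $N$ is replaced by $\Phi(\cV_\lambda)=V_\lambda\otimes R$. So the scalar is $1$.
\end{proof}
\begin{remark}
At $z=-1$ the theorem becomes Lukac's identification of $Q_\lambda$ with $s_\lambda$. By (T2) we have $\ch(X\boxtimes Y)=\ch X\cdot\ch Y$. So his multiplication rule lifts too: the Poincar\'e series of the closures multiply with Macdonald's structure constants.

Macdonald polynomials replace Schur functions in the refined Chern--Simons theory of \cite{AS}. They were obtained as Euler characteristics of complexes over current superalgebras, by orthogonalizing projective modules, in \cite{Kho} (see also \cite{KKM}). The object $\bQ_\lambda$ arises from $\bS_\lambda$ in the same way.
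\end{remark}

We put $h(X)=\dim\HHH^0(X)$.

\begin{theorem}\label{T-shape}
For any complex $X$ of shape $\lambda$ we have
\[
 \AH(X)\cong G_\lambda^*\otimes\HHH^0(X).
\]
Consequently
\begin{align*}
 \ch X&=h(X)\,t^{-n(\lambda)}c_\lambda\,P_\lambda(q,t),\\
 \sum_ka^k\dim\HHH^k(X)&=h(X)\prod_{(i,j)\in\lambda}(1+aq^jt^{-i-1}).
\end{align*}
\end{theorem}
\begin{proof}
Lemma \ref{L-shape} lets us apply theorem \ref{T-block} to $\Delta(X)$. The invariants are $\HHH^0(X)$ by lemma \ref{L-hhh}. The two formulas follow from (\ref{E-haiman}), (\ref{E-hooks}) and lemma \ref{L-hhh}.
\end{proof}

\begin{corollary}\label{C-am}
We have $h(\bp_\lambda B)=\chi^\lambda(B)\,t^{n(\lambda)}/c_\lambda$ for any $B$ in the cell $\lambda$. The lift of the Aiston--Morton element satisfies
\[
 \ch\be_\lambda=\frac{s^{-n(\lambda)}c_\lambda}{c_{(\lambda_1)}c_{(\lambda_2)}\cdots}\,P_\lambda(q,t).
\]
\end{corollary}
\begin{proof}
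The first formula follows by comparing theorems \ref{T-main} and \ref{T-shape}. For one row and $B=R$ it reads $h(\bp_{(k)})=1/c_{(k)}$. So lemma \ref{L-am} gives $h(\be_\lambda)=s^{n(\lambda)}/\prod_ic_{(\lambda_i)}$, and theorem \ref{T-shape} applies.
\end{proof}
\begin{remark}
For one row, these formulas give the Poincar\'e series of the stable homology of torus links, which was found by Hogancamp \cite{Hog}.
\end{remark}

It remains to treat the idempotent of a standard tableau $T=(\lambda^1\subset\cdots\subset\lambda^n)$. Let $T^-$ be $T$ without its last box. We define complexes of sheaves by $\cF_T=\cV_{(1)}$ for $n=1$ and
\[
 \cF_T=\Gamma_{\lambda^n}\bigl(\alpha\,\cF_{T^-}\bigr)\qquad\mbox{for }n\geq2.
\]
They have an affine description. Let $O_k$ be the coordinate ring of $U_{\lambda^k}$. Let $O_{k-1,k}$ be the coordinate ring of the part of the divisor $y_k=0$ of $\Hilb_{k-1,k}$ that lies in $U_{\lambda^{k-1}}\times U_{\lambda^k}$, with $O_{0,1}=\C[x_1]$. Then
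\[
 \cA_T=O_{0,1}\otimes^L_{O_1}O_{1,2}\otimes^L_{O_2}\cdots\otimes^L_{O_{n-1}}O_{n-1,n}
\]
is the dg algebra of functions on a chart of the derived flag Hilbert scheme. Let $\mathfrak l_T$ be the ideal generated by the ideals of all the $L_{\lambda^k}\subset U_{\lambda^k}$.

\begin{theorem}\label{T-tableau}
For any standard tableau $T$ of shape $\lambda$ we have $\Delta(\bp_T)\cong\Psi(\cF_T)$ in $\cC_n$. Moreover
\[
 \HHH^0(\bp_T)\cong\bigoplus_iz^iH^i_{\mathfrak l_T}(\cA_T),\qquad
 \AH(\bp_T)\cong G_\lambda^*\otimes\bigoplus_iz^iH^i_{\mathfrak l_T}(\cA_T),
\]
where each local cohomology group carries its torus weights in $t$ and $q$.
\end{theorem}
\begin{proof}
The first claim is clear for $n=1$. If it holds for $T^-$, then (\ref{E-model}) and (\ref{E-alpha}) give $\Delta(\bp_{T^-}\boxtimes\C[x_n])\cong\Psi(\alpha\cF_{T^-})$. Theorem \ref{T-layer} now gives the claim for $T$.

By lemmas \ref{L-hhh} and \ref{L-koszul}, $\HHH^0(\bp_T)$ is the cohomology of $\Phi(\cF_T)^{S_n}=R\Gamma(\cF_T)$. The complex $\cF_{T^-}$ is a direct image from the affine open set $U_{\lambda^{n-1}}$. By base change, the sections of $\alpha\cF_{T^-}$ over $U_\lambda$ are therefore $R\Gamma(\cF_{T^-})\otimes^L_{O_{n-1}}O_{n-1,n}$. The functor $\Gamma_\lambda$ tensors this with the \v{C}ech complex for local cohomology along $L_\lambda$. The tensor product of these \v{C}ech complexes for $\lambda^1,\ldots,\lambda^n$ is the one for $\mathfrak l_T$. Hence $R\Gamma(\cF_T)\cong R\Gamma_{\mathfrak l_T}(\cA_T)$ by induction. The last claim follows from theorem \ref{T-shape}.
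\end{proof}
\begin{remark}
The dg flag Hilbert scheme and the role of $\alpha$ were proposed in \cite{GNR}, where $\bp_T$ is expected to correspond to a renormalized skyscraper sheaf at the fixed point $T$. Theorem \ref{T-tableau} proves a precise form of this for closures, with local cohomology as the renormalization. Versions of the conjectures of \cite{GNR} for braids were proved in \cite{OR} and \cite{HL}. A separate conjecture of \cite{GNR} describes the ring $\End(\bp_T)$. In general this ring differs from $\HHH^0(\bp_T)$, and we do not compute it.
\end{remark}

\end{document}
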